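\documentclass{article}
\usepackage[tbtags]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{{\rm d}}
\newcommand{\dbl}{{\rm d}_{\rm BL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Mean-field limit and large deviations for the doubly parabolic Keller--Segel particle system in the plane}
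\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian particles in the plane that are attracted by a diffusing chemical which they produce. The interaction is singular and depends on the whole past of the system. We prove that the empirical measure of the trajectories converges to the McKean--Vlasov diffusion of the doubly parabolic Keller--Segel equation. This holds without smoothing, for every sensitivity $\chi$ and up to the blow-up time, and deviations have exponentially small probability. In the whole subcritical range $\chi<8\pi$ we prove a full large deviation principle with an explicit good rate function. Earlier work on this system identified subsequential limits for small $\chi$. The proof adapts the decoupling technique of Baldasso, Pereira and Reis to an interaction that is not square integrable.
\end{abstract}

\section{Introduction}

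The Keller--Segel equation~\cite{ks} describes cells that move up the gradient of a chemical which they secrete. In its original, doubly parabolic form it reads
\begin{equation}\label{eq:KS}
\partial_t\rho=\Delta\rho-\chi\nabla\cdot(\rho\nabla c),\qquad
\theta\,\partial_tc=\Delta c-\lambda c+\rho \qquad\text{in }\R^2,
\end{equation}
where $\chi,\theta>0$, $\lambda\geq0$ and $\rho_0$ is a probability density. Solutions are global when $\chi<8\pi$~\cite{cc,mizoguchi}. Large global solutions also exist above this threshold when $\theta$ is large~\cite{bgk}.

Let $g_t(z)=(4\pi t)^{-1}e^{-|z|^2/4t}$, $K_t=\theta^{-1}e^{-\lambda t/\theta}g_{t/\theta}$ and $c^0_t=\theta K_t*c_0$. Solving the second equation of~\eqref{eq:KS} by Duhamel's formula leads to the particle system
\begin{equation}\label{eq:intro}
\d X^i_t=\sqrt2\,\d W^i_t+\chi\nabla c^0_t(X^i_t)\,\d t+\frac{\chi}{N}\sum_{j\neq i}\int_0^t\nabla K_{t-s}(X^i_t-X^j_s)\,\d s\,\d t .
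\end{equation}
Each particle feels the entire past of the others, through a kernel that is singular on the diagonal of space-time. We are interested in the empirical measure of the trajectories,
\[
L_N=\frac1N\sum_{i=1}^N\delta_{X^i}.
\]

The basic question is whether~\eqref{eq:intro} approximates~\eqref{eq:KS}. We answer it for independent initial positions with a bounded density, and we also describe the atypical behaviour of the system. Our results are the following (see Section~\ref{sec:main}).
\begin{enumerate}
\item\label{s:lln} For every $\chi$, and on every time interval on which~\eqref{eq:KS} has a bounded solution, $L_N$ converges to the law of the associated McKean--Vlasov diffusion. The probability of a fixed deviation is exponentially small in $N$.
\item\label{s:ldp} If $\chi<8\pi$, then $L_N$ satisfies a large deviation principle on every time interval. The rate of a law $\mu$ is its entropy relative to a single particle moving in the chemical field produced by $\mu$.
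\end{enumerate}
Both statements apply to the singular system and to any smoothing of it that vanishes as $N\to\infty$, at any speed. To our knowledge, convergence of the full sequence for~\eqref{eq:intro} was not known for any $\chi>0$, and no large deviation principle was available.

\bigskip
\noindent\textbf{Related works.} The probabilistic interpretation of~\eqref{eq:KS} is due to Talay and Toma\v{s}evi\'c~\cite{tt} on the line and to Toma\v{s}evi\'c~\cite{tomasevic} in the plane. On the line the interaction is subcritical, and Jabir, Talay and Toma\v{s}evi\'c~\cite{jtt} proved propagation of chaos by Girsanov transforms. Systems with a smoothed interaction were studied by Stevens~\cite{stevens} and by Budhiraja and Fan~\cite{bf}.

The closest work is that of Fournier and Toma\v{s}evi\'c~\cite{ft}. They consider~\eqref{eq:intro} with $\chi$ below an explicit threshold, which depends on $\theta$ and is much smaller than $8\pi$. They show that the system has a solution for each $N$, that the empirical measures are tight, and that every limit point solves a nonlinear martingale problem. Their initial conditions are more general than ours. We remove the smallness of $\chi$, prove that the limit is unique, and work at the exponential scale.

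More is known in the parabolic--elliptic case $\theta=0$; see Fournier and Jourdain~\cite{fj}, Bresch, Jabin and Wang~\cite{bjw}, and Tardy~\cite{tardy}. There the system is a Markov process with a symmetric gradient interaction. These properties are lost when $\theta>0$.

On the side of large deviations, Baldasso, Pereira and Reis~\cite{bpr} treat path-dependent interactions that are bounded and Lipschitz. Hoeksema, Holding, Maurelli and Tse~\cite{hhmt} allow subcritical singularities. Recent works of Ji, Sun and Wu~\cite{jsw} and of Ji~\cite{ji} concern Dean--Kawasaki equations with an instantaneous Keller--Segel interaction. None of these covers~\eqref{eq:intro}.

\bigskip
\noindent\textbf{Proof overview.} We follow the plan of~\cite{bpr}, which builds on Cabana and Touboul~\cite{ct}. Freezing the empirical measure at a law $\nu$ makes the particles independent, with a common law $Q_\nu$. One compares the true system with the frozen one only on the event that $L_N$ is close to $\nu$. This gives the rate function $\mu\mapsto I(\mu|Q_\mu)$. Its zeros are the fixed points of $\nu\mapsto Q_\nu$, and the law of large numbers follows.

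In~\cite{bpr} the comparison rests on moments of Radon--Nikodym derivatives. Here the force exerted by one particle has size $1/|z|$, which is not locally square integrable, and those bounds are not available. We condition on the event instead, and represent the conditioned system by controls, as in F\"ollmer~\cite{follmer} and Budhiraja, Dupuis and Fischer~\cite{bdf}.

Two estimates then make the comparison work. The first shows that close encounters are negligible as long as no small ball carries too much mass. It uses a pair of It\^o formulas from~\cite{fj,ft}, together with Hedberg's splitting~\cite{hedberg}, which lets small local mass play the role of small $\chi$. The second is a bootstrap over scales, showing that every limit has a square integrable density. For $\chi<8\pi$, the classical free energy of~\eqref{eq:KS} (see~\cite{cc}) finally shows that concentration of mass has infinite cost.

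\bigskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects notation and classical facts. Section~\ref{sec:model} defines the model, and Section~\ref{sec:main} states the results. The three main lemmas are stated in Section~\ref{sec:lemmas} and proved in Sections~\ref{sec:rate}, \ref{sec:estimates} and~\ref{sec:decoupling}. Statement~\ref{s:lln} is proved in Section~\ref{sec:lln} and Statement~\ref{s:ldp} in Section~\ref{sec:ldp}. The appendices contain the construction of the particle system and an entropy identity.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Fix $T>0$. Let $\sC=C([0,T];\R^2)$, with canonical process $x(t)$ and filtration $(\sF_t)$. The space $\sM_1(\sC)$ of probability measures carries the bounded Lipschitz distance $\dbl$. For $\mu\in\sM_1(\sC)$ we write $\mu_t$ for the law of $x(t)$, and also for its density when it has one. Balls $B(z,r)$ are closed. The norm of $L^q([0,\tau];L^r(\R^2))$ is $\|\cdot\|_{q,r}$, where $\tau$ will be clear from the context.

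We use the parabolic size
\[
p(u,z)=(u+|z|^2)^{1/2},\qquad u\geq0,\ z\in\R^2,
\]
and the cutoff $\zeta(r)=\min\{1,(2-r)_+\}$.

Throughout, $\rho_0$ is a bounded probability density with finite first moment. We denote by $P$ the law of $X_0+\sqrt2W$, where $W$ is a planar Brownian motion and $X_0\sim\rho_0$ is independent of $W$.

\subsection{Relative entropy}

We write $I(\mu|\nu)$ for the relative entropy, and $I_\tau(\mu|\nu)$ for that of the restrictions to $\sF_\tau$. Set
\[
\sE_\tau=\{\mu\in\sM_1(\sC):I_\tau(\mu|P)<\infty\}.
\]
For bounded $f$,
\begin{equation}\label{eq:gibbs}
\log\int e^f\,\d\nu=\sup_\mu\Big\{\int f\,\d\mu-I(\mu|\nu)\Big\}.
\end{equation}
The resulting upper bound for $\int f\,\d\mu$ is the entropy inequality, and it extends to all $f\geq0$. For events it gives
\begin{equation}\label{eq:event}
\mu(A)\log\frac1{\nu(A)}\leq I(\mu|\nu)+\log2 .
\end{equation}

The following form of Girsanov's theorem is classical; see~\cite{follmer,leonard}.

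\begin{lemma}\label{lem:girsanov}
\begin{enumerate}
\item\label{g:1} Let $W$ be a Brownian motion in $\R^n$ on a filtered space $(\Omega,(\sG_t),\P)$, and let $I(\tilde\P|\P)<\infty$. There is a progressive process $v$ such that $W-2^{-1/2}\int_0^\cdot v_s\,\d s$ is a Brownian motion under $\tilde\P$, and
\[
I\big(\tilde\P|_{\sG_0}\,\big|\,\P|_{\sG_0}\big)+\frac14\tilde\E\int_0^T|v_t|^2\,\d t\leq I(\tilde\P|\P).
\]
\item\label{g:2} We have $\mu\in\sE_\tau$ if and only if $I(\mu_0|\rho_0)<\infty$ and $\mu$ is, on $[0,\tau]$, the law of a process $X=X_0+\int_0^\cdot\alpha_s\,\d s+\sqrt2W$ with $\alpha$ progressive and $\E\int_0^\tau|\alpha_t|^2\,\d t<\infty$. In that case the canonical process has a drift $\beta^\mu$ under $\mu$, given by $\beta^\mu(t,X)=\E[\alpha_t\,|\,X_s,\,s\leq t]$, and
\[
I_\tau(\mu|P)=I(\mu_0|\rho_0)+\frac14E_\mu\int_0^\tau|\beta^\mu|^2\,\d t .
\]
\end{enumerate}
\end{lemma}

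Let $\sJ(f)=\int|\nabla f|^2/f$ be the Fisher information. Put
\[
\gamma(z)=\frac1{2\pi}(1+|z|^2)^{-3/2},\qquad V=-\log\gamma .
\]
Then $\gamma$ is a probability density and $|\nabla V|\leq3/2$. The next lemma is also classical; Appendix~\ref{app:entropy} recalls its proof.

\begin{lemma}\label{lem:fisher}
Let $\mu\in\sE_\tau$. Then
\[
I(\mu_0|\gamma)\leq C\big(1+I(\mu_0|\rho_0)\big),\qquad \int_0^\tau\sJ(\mu_t)\,\d t\leq C\big(1+I_\tau(\mu|P)\big),
\]
where $C$ depends only on $\rho_0$ and $T$. Put $\bar\beta(t,z)=E_\mu[\beta^\mu_t\,|\,x(t)=z]$ and $j=\mu\bar\beta-\nabla\mu$. Then $\partial_t\mu+\nabla\cdot j=0$ and, for $t\leq\tau$,
\begin{equation}\label{eq:entropy_identity}
I(\mu_t|\gamma)=I(\mu_0|\gamma)+\int_0^t\!\!\int(\nabla\log\mu_s+\nabla V)\cdot j_s\,\d z\,\d s .
\end{equation}
\end{lemma}

\subsection{Large deviation principle}

We say that $L_N$ satisfies a large deviation principle with good rate function $H$ if the sets $\{H\leq M\}$ are compact and
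\[
\liminf_{N\to\infty}\frac1N\log\P(L_N\in O)\geq-\inf_OH,\qquad
\limsup_{N\to\infty}\frac1N\log\P(L_N\in F)\leq-\inf_FH
\]
for all open sets $O$ and closed sets $F$ of $\sM_1(\sC)$.

\section{The particle system and related objects}\label{sec:model}

\subsection{General assumptions}

Most of the argument uses only the size of the kernel. We therefore work with general data satisfying the following conditions.
\begin{enumerate}
\item[(A1)] The initial law $\rho_0$ has a bounded density and a finite first moment.
\item[(A2)] The external drift $e:[0,T]\times\sC\to\R^2$ is bounded and progressive, and $e(t,\cdot)$ is continuous for each $t$.
\item[(A3)] The kernels $k$ and $k_N$ are continuous maps from $([0,T]\times\R^2)\setminus\{(0,0)\}$ to $\R^2$. They satisfy $|k|,|k_N|\leq\kappa p^{-3}$ for some $\kappa\geq1$, and $k_N\to k$ locally uniformly.
\end{enumerate}

The \emph{Keller--Segel case} is the choice
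\[
k(u,z)=\chi\nabla K_u(z)=-\frac{\chi\theta z}{8\pi u^2}\,e^{-\lambda u/\theta-\theta|z|^2/4u},\qquad e(t,x)=\chi\nabla c_t^0(x(t)),
\]
with $c_0\in H^1\cap W^{1,\infty}$ and $e(0,\cdot)=0$. It satisfies (A2) and (A3), with $\kappa$ depending on $\chi$ and $\theta$. The system~\eqref{eq:intro} corresponds to $k_N=k$. Smoothed kernels such as $k_N=(1-\zeta(p/r_N))k$, with any $r_N\to0$, are also allowed.

\subsection{Definition}

For paths $X^1,\dots,X^N$ set
\begin{align*}
b^i_t&=e(t,X^i)+\frac1N\sum_{j\neq i}\int_0^tk_N(t-s,X^i_t-X^j_s)\,\d s,\\
S^i_t&=\frac1N\sum_{j\neq i}\int_0^tp(t-s,X^i_t-X^j_s)^{-7/2}\,\d s,\qquad
R^i_t=\frac1N\sum_{j\neq i}|X^i_t-X^j_t|^{-3/2}.
\end{align*}
The integrals defining $b^i_t$ converge absolutely when $S^i_t<\infty$.

For large $\chi$, a group of particles may collapse to a point, and we do not try to continue the dynamics beyond that. We measure concentration by
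\[
m^\delta_t(\nu)=\sup_{s\leq t}\,\sup_{z\in\R^2}\int\zeta\big(|y-z|/\delta\big)\,\nu_s(\d y),\qquad 0<\delta\leq1 .
\]
This quantity is jointly continuous in $(t,\nu)$ and nondecreasing in $t$ and $\delta$. If the marginals of $\nu$ have no atoms, then $m^\delta_T(\nu)\to0$ as $\delta\to0$, by compactness of $\{\nu_t:t\leq T\}$.

Let $\eps\in(0,1)$ be the constant of Lemma~\ref{lem:estimates} below. It depends only on $\kappa$. Define
\[
\tau_\delta=\inf\{t:m_t^\delta(L_N)\geq\eps\}\wedge T,
\]
and fix an arbitrary sequence $\delta_N\in(0,1]$ tending to zero.

\begin{definition}\label{def:solution}
A solution of the $N$-particle system consists of a filtered probability space, a Brownian motion $(W^1,\dots,W^N)$ in $\R^{2N}$, and continuous adapted processes $X^1,\dots,X^N$ on $[0,T]$. We require that the $X^i_0$ be independent with law $\rho_0$ and that, almost surely, for all $i$,
\begin{equation}\label{eq:system}
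\int_0^{\tau_{\delta_N}}S^i_t\,\d t<\infty,\qquad
X^i_t=X^i_0+\int_0^tb^i_s\,\d s+\sqrt2\,W^i_t\quad\text{for }t\leq\tau_{\delta_N}.
\end{equation}
\end{definition}

Nothing is required after $\tau_{\delta_N}$. Our theorems show that $\tau_{\delta_N}=T$ with overwhelming probability, and on that event the equation holds on all of $[0,T]$.

\begin{proposition}[Proof in Appendix~\ref{app:existence}]\label{prop:existence}
A solution exists for every $N\geq2$ and every $\delta_N$.
\end{proposition}

From now on we fix, for each $N$, an arbitrary solution.

\subsection{The decoupling family and McKean--Vlasov diffusions}

For $\nu\in\sM_1(\sC)$ let
\[
k\star\nu(t,z)=\int_0^t\!\!\int k(t-s,z-y)\,\nu_s(\d y)\,\d s,\qquad b_\nu(t,x)=e(t,x)+k\star\nu(t,x(t)).
\]
We set $k\star\nu=0$ where the integral does not converge absolutely. Thus $b_\nu$ is the drift of a particle when the empirical measure is frozen at $\nu$.

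\begin{definition}\label{def:family}
For $\nu\in\sE_\tau$, let $Q_\nu$ be the measure on $\sF_\tau$ with density $\exp(D^\nu)$ with respect to $P$, where
\[
D^\nu=\frac12\int_0^\tau b_\nu\cdot\d x(t)-\frac14\int_0^\tau|b_\nu|^2\,\d t .
\]
A McKean--Vlasov law on $[0,\tau]$ is an element $\mu\in\sE_\tau$ such that $\mu=Q_\mu$ on $\sF_\tau$.
\end{definition}

Lemma~\ref{lem:rate} shows that $Q_\nu$ is a probability measure. It is the law of the diffusion with drift $b_\nu$ started from $\rho_0$. The candidate rate function is
\begin{equation}\label{eq:rate}
H_\tau(\mu)=\begin{cases}I_\tau(\mu|Q_\mu),&\mu\in\sE_\tau,\\ \infty,&\text{otherwise},\end{cases}\qquad H=H_T .
\end{equation}

\section{Statement of main results}\label{sec:main}

\begin{theorem}[Proof in Section~\ref{sec:lln}]\label{t:lln}
Assume (A1)--(A3), and suppose that there is a McKean--Vlasov law $\mu^*$ on $[0,T]$. Then it is unique and, for every $\eta>0$,
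\[
\limsup_{N\to\infty}\frac1N\log\P\big(\tau_{\delta_N}<T\ \text{ or }\ \dbl(L_N,\mu^*)\geq\eta\big)<0 .
\]
\end{theorem}

\begin{theorem}[Proof in Section~\ref{sec:ldp}]\label{t:ldp}
Assume (A1)--(A3).
\begin{enumerate}
\item\label{ldp:local} If the marginals of $\mu\in\sM_1(\sC)$ have no atoms, then
\[
\lim_{\eta\to0}\limsup_{N\to\infty}\frac1N\log\P\big(\dbl(L_N,\mu)<\eta\big)=-H(\mu),
\]
and the same holds with $\liminf$ in place of $\limsup$.
\item\label{ldp:full} In the Keller--Segel case with $\chi<8\pi$, the sequence $L_N$ satisfies a large deviation principle with good rate function $H$. Moreover, $\frac1N\log\P(\tau_{\delta_N}<T)\to-\infty$.
\end{enumerate}
\end{theorem}

By a bounded solution of~\eqref{eq:KS} on $[0,T]$ we mean a bounded family of probability densities $\rho\in C([0,T];L^1)$ such that
\begin{equation}\label{eq:mild}
\rho_t=g_t*\rho_0-\chi\int_0^t\nabla g_{t-s}*(\rho_s\nabla c_s)\,\d s,\qquad c_t=c^0_t+\int_0^tK_{t-s}*\rho_s\,\d s,
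\end{equation}
where the first convolution under the integral includes a scalar product.

\begin{corollary}[Proof in Section~\ref{sec:lln}]\label{cor:KS}
In the Keller--Segel case, the hypothesis of Theorem~\ref{t:lln} holds in each of the following situations.
\begin{enumerate}
\item The sensitivity $\chi$ is arbitrary and~\eqref{eq:KS} has a bounded solution $\rho$ on $[0,T]$. In this case $\mu^*_t=\rho_t$ for all $t$.
\item The sensitivity satisfies $\chi<8\pi$, and $T$ is arbitrary.
\end{enumerate}
\end{corollary}

By the Borel--Cantelli lemma, $L_N\to\mu^*$ almost surely under any coupling of the systems. For exchangeable solutions we also obtain propagation of chaos~\cite{sznitman}: the law of $(X^1,\dots,X^n)$ converges to $(\mu^*)^{\otimes n}$ for each $n$.

\begin{remark}
We do not prove uniqueness, or almost sure global existence, for the singular system at fixed $N$. The theorems hold for every choice of solutions. For $\chi\geq8\pi$ we obtain only the local principle in Theorem~\ref{t:ldp}.
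\end{remark}

\section{Fundamental lemmas}\label{sec:lemmas}

The first lemma concerns the decoupling family and the rate function. It does not involve the particles.

\begin{lemma}[Rate-function Lemma]\label{lem:rate}
Let $\tau\in[0,T]$.
\begin{enumerate}
\item\label{r:formula} If $\nu\in\sE_\tau$, then $Q_\nu$ is a probability measure and $D^\nu$ has all exponential moments under $P$. For $\mu\in\sE_\tau$,
\begin{equation}\label{eq:formula}
\begin{split}
I_\tau(\mu|Q_\nu)&=I_\tau(\mu|P)-E_\mu D^\nu\\
&=I(\mu_0|\rho_0)+\frac14E_\mu\int_0^\tau|\beta^\mu-b_\nu|^2\,\d t<\infty .
\end{split}
\end{equation}
\item\label{r:unique} Any two McKean--Vlasov laws on $[0,\tau]$ agree on $\sF_\tau$.
\item\label{r:dense} If $\mu\in\sE_T$, there are $\mu^n\in\sE_T$ with $\mu^n\to\mu$ and $H(\mu^n)\to H(\mu)$, such that $\d\mu^n/\d P$ is bounded and $\beta^{\mu^n}-b_{\mu^n}$ satisfies (A2).
\item\label{r:subcritical} In the Keller--Segel case with $\chi<8\pi$, there is $C$, independent of $\mu$ and $\tau$, such that
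\[
m^\delta_\tau(\mu)\leq C\,\frac{1+H_\tau(\mu)}{\log(1/\delta)}\qquad\text{for all }\delta\leq1/2 .
\]
\end{enumerate}
\end{lemma}

The second lemma contains the two estimates that hold in the absence of concentration.

\begin{lemma}[Fundamental estimates]\label{lem:estimates}
There is $\eps\in(0,1)$, depending only on $\kappa$, such that the following holds for every $\delta\in(0,1]$.
\begin{enumerate}
\item\label{e:particles} Let $X^1,\dots,X^N$ be continuous adapted processes with $\int_0^{\tau_\delta}S_t^i\,\d t<\infty$ almost surely. Suppose that $\d X^i=(b^i+v^i)\,\d t+\sqrt2\,\d W^i$ on $[0,\tau_\delta]$, with $v^i$ progressive. Then
\[
\frac1N\sum_{i}\E\int_0^{\tau_\delta}\big(R^i_t+S^i_t+|b^i_t|^{3/2}\big)\,\d t\leq C_\delta\Big(1+\frac1N\sum_i\E\int_0^T|v^i_t|^2\,\d t\Big),
\]
where $C_\delta$ depends only on $\delta$, $\kappa$, $T$ and $\|e\|_\infty$.
\item\label{e:limit} Let $X$ have law $\mu$ and satisfy $\d X=(b_\mu(t,X)+v_t)\,\d t+\sqrt2\,\d W$ on $[0,\tau]$, with $v$ progressive and $\tau>0$ deterministic. Assume that $m^\delta_\tau(\mu)\leq\eps$ and
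\begin{equation}\label{eq:apriori}
\int_0^\tau\!\!\iint|z-y|^{-3/2}\,\mu_t(\d z)\,\mu_t(\d y)\,\d t<\infty .
\end{equation}
Then
\[
H_\tau(\mu)\leq I(\mu_0|\rho_0)+\frac14\E\int_0^\tau|v_t|^2\,\d t .
\]
\end{enumerate}
\end{lemma}

The third lemma compares the particle system with the decoupling family. For fixed $\delta$, let $\hat L_N$ be the empirical measure of the stopped paths $\hat X^i=X^i_{\cdot\wedge\tau_\delta}$.

\begin{lemma}[Decoupling Lemma]\label{lem:decoupling}
Fix $\delta\in(0,1]$ and $M\in[0,\infty)$. Let $A_N$ be events with $\limsup_N\frac1N\log\P(A_N)\geq-M$. Then there are $\mu\in\sM_1(\sC)$, $\tau\in[0,T]$ and, along a subsequence, outcomes $\omega_N\in A_N$ such that
\[
(\hat L_N,\tau_\delta)(\omega_N)\to(\mu,\tau)\qquad\text{and}\qquad H_\tau(\mu)\leq M .
\]
If $m^\delta_\tau(\mu)<\eps$, then $\tau_\delta(\omega_N)=T$ for large $N$. In that case $\tau=T$ and $L_N(\omega_N)\to\mu$.
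\end{lemma}

Sections~\ref{sec:lln} and~\ref{sec:ldp} use only the statements above.

\section{Rate-function Lemma}\label{sec:rate}

\subsection{When $Q_\nu$ is well defined}

For a probability density $f$ in the plane and $1\leq q<\infty$, the Gagliardo--Nirenberg inequality gives $\|f\|_q\leq C_q\,\sJ(f)^{1-1/q}$ (see~\cite{fhm}). By Lemma~\ref{lem:fisher},
\begin{equation}\label{eq:norms}
\|\mu\|_{4,4/3}^4+\|\mu\|_{2,2}^2+\|\mu\|_{3/2,3}^{3/2}\leq C\big(1+I_\tau(\mu|P)\big).
\end{equation}
By (A3), $\|k(u,\cdot)\|_{12/7}\leq Cu^{-11/12}$. Young's inequality in space and the Hardy--Littlewood--Sobolev inequality in time therefore give
\begin{equation}\label{eq:smoothing}
\|k\star f\|_{6,3}\leq C\|f\|_{4,4/3},
\end{equation}
with $C$ independent of $\tau$. Finally, by H\"older's inequality and~\eqref{eq:norms},
\begin{equation}\label{eq:krylov}
E_\mu\int_0^\tau|f(t,x(t))|^2\,\d t\leq\|f\|_{6,3}^2\,\|\mu\|_{3/2,3}\leq C\|f\|_{6,3}^2\big(1+I_\tau(\mu|P)\big)^{2/3}.
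\end{equation}

Let $\nu\in\sE_\tau$ and $Y=\int_0^\tau|b_\nu|^2\,\d t$. The three bounds show that
\[
E_\mu Y\leq C_\nu\big(1+I_\tau(\mu|P)\big)^{2/3}\qquad\text{for all }\mu\in\sE_\tau .
\]
The right-hand side is sublinear in the entropy. Applying~\eqref{eq:gibbs} to $\alpha(Y\wedge n)$ and letting $n\to\infty$, we get $E_Pe^{\alpha Y}<\infty$ for every $\alpha$.

Novikov's criterion shows that $Q_\nu$ is a probability measure. Write $e^{\alpha D^\nu}$ as the square root of an exponential martingale times $e^{C_\alpha Y}$. The Cauchy--Schwarz inequality then gives $E_Pe^{\alpha D^\nu}<\infty$ for all real $\alpha$. For $\mu\in\sE_\tau$ we have
\begin{equation}\label{eq:meanD}
E_\mu D^\nu=E_\mu\int_0^\tau\Big(\frac12b_\nu\cdot\beta^\mu-\frac14|b_\nu|^2\Big)\d t .
\end{equation}
Together with Lemma~\ref{lem:girsanov}, this gives~\eqref{eq:formula} and proves Item~\ref{r:formula}.

\subsection{Comparing two members of the family}

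For probability densities $f_1,f_2$, let $h(f_1,f_2)=\|\sqrt{f_1}-\sqrt{f_2}\|_2^2$. This is bounded both by $I(f_1|f_2)$ and by $\|f_1-f_2\|_1$. H\"older's inequality gives
\[
\|f_1-f_2\|_{4/3}\leq h(f_1,f_2)^{1/2}\big(\|f_1\|_2^{1/2}+\|f_2\|_2^{1/2}\big).
\]
Hence, by~\eqref{eq:smoothing}, for $\mu,\nu\in\sE_\tau$,
\begin{equation}\label{eq:comparison}
\|k\star\mu-k\star\nu\|_{6,3}^4\leq C\int_0^\tau h(\mu_s,\nu_s)^2\big(\|\mu_s\|_2^2+\|\nu_s\|_2^2\big)\,\d s .
\end{equation}

Let $\mu$ and $\nu$ be McKean--Vlasov laws on $[0,\tau]$, and put $\phi(t)=I_t(\mu|\nu)$. By~\eqref{eq:formula},
\[
\phi(t)=\frac14E_\mu\int_0^t|b_\mu-b_\nu|^2\,\d s,
\]
which is bounded on $[0,\tau]$. Apply~\eqref{eq:krylov} and~\eqref{eq:comparison} on $[0,t]$, and use $h(\mu_s,\nu_s)\leq\phi(s)$. We obtain
\[
\phi(t)^2\leq C_\mu\int_0^t\phi(s)^2\big(\|\mu_s\|_2^2+\|\nu_s\|_2^2\big)\,\d s .
\]
The weight is integrable by~\eqref{eq:norms}, so Gronwall's lemma gives $\phi=0$. This proves Item~\ref{r:unique}.

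\subsection{Approximation by bounded drifts}

Let $\mu\in\sE_T$. Truncate $\d\mu/\d P$ from above and below, approximate it in $L^1(P)$ by smooth cylinder functions with the same bounds, and normalize. This gives laws $\mu^n$ such that $\mu^n\to\mu$ in total variation and $I(\mu^n|P)\to I(\mu|P)$. Their densities have the form $\Psi(x(t_0),\dots,x(t_l))$, where $\Psi$ is smooth, bounded, bounded away from zero, and has bounded derivatives.

Put $Z_t=E_P[\Psi|\sF_t]$ and $Z_t'=E_P[\sum_{i:t_i>t}\nabla_i\Psi\,|\,\sF_t]$. Both are integrals over future Gaussian increments, so they are bounded and continuous in the path. It\^o's formula gives $\d Z_t=Z'_t\cdot\d x(t)$. Hence $\beta^{\mu^n}=2Z'/Z$, which satisfies (A2).

The marginals of $\mu^n$ have uniformly bounded densities, and $\|k(u,\cdot)\|_1\leq Cu^{-1/2}$. So $k\star\mu^n$ is bounded and continuous in $z$, and $b_{\mu^n}$ satisfies (A2) as well.

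It remains to prove that $H(\mu^n)\to H(\mu)$. By~\eqref{eq:norms} and~\eqref{eq:comparison}, $\|k\star\mu^n-k\star\mu\|_{6,3}\to0$. Then~\eqref{eq:krylov}, \eqref{eq:meanD} and the Cauchy--Schwarz inequality give
\[
E_{\mu^n}\big[D^{\mu^n}-D^\mu\big]\to0 .
\]
For every $\alpha,l>0$, the entropy inequality yields
\[
E_{\mu^n}\big[|D^\mu|\mathbf 1_{|D^\mu|>l}\big]\leq\frac1\alpha\Big(I(\mu^n|P)+\log E_P\exp\big(\alpha|D^\mu|\mathbf 1_{|D^\mu|>l}\big)\Big).
\]
Let $l\to\infty$ and then $\alpha\to\infty$. This shows that $D^\mu$ is uniformly integrable under the laws $\mu^n$, so $E_{\mu^n}D^\mu\to E_\mu D^\mu$. Item~\ref{r:dense} now follows from~\eqref{eq:formula}.

\subsection{The cost of concentration}

We prove Item~\ref{r:subcritical}, and may assume that $\mu\in\sE_\tau$. We claim that
\begin{equation}\label{eq:entropy_bound}
\sup_{t\leq\tau}I(\mu_t|\gamma)\leq C\big(1+H_\tau(\mu)\big).
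\end{equation}
Since $\gamma(B(z,2\delta))\leq2\delta^2\leq\delta$, the claim and~\eqref{eq:event} give the result. For $\tau=0$ the claim is part of Lemma~\ref{lem:fisher}, so let $\tau>0$.

Let $c$ solve $\theta\partial_tc=\Delta c-\lambda c+\mu$ with initial datum $c_0$. Then $b_\mu=\chi\nabla c(t,x(t))$. Since $\|\mu\|_{2,2}<\infty$, the $L^2$ theory of the heat equation gives $c\in C([0,\tau];H^1)\cap L^2([0,\tau];H^2)$ and $\|\partial_tc\|_{2,2}<\infty$. It also gives
\[
\Big[\frac12\int\big(|\nabla c_s|^2+\lambda c_s^2\big)\Big]_{s=0}^{s=t}=\int_0^t\!\!\int\mu_s\,\partial_sc_s-\theta\int_0^t\|\partial_sc_s\|_2^2\,\d s .
\]

By Ladyzhenskaya's inequality, $\|\nabla c\|_{4,4}<\infty$. The current $j$ of Lemma~\ref{lem:fisher} satisfies $\|j\|_{4/3,4/3}\leq\|\sqrt\mu\|_{4,4}\|j/\sqrt\mu\|_{2,2}<\infty$. We may therefore test $\partial_t\mu+\nabla\cdot j=0$ against a spatial mollification of $c$ and pass to the limit. For every $t$ with $\mu_t\in L^2$, this yields
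\[
\Big[\int c_s\mu_s\Big]_{s=0}^{s=t}=\int_0^t\!\!\int\big(\mu_s\,\partial_sc_s+\nabla c_s\cdot j_s\big).
\]

Define the free energy
\[
\Phi_t=I(\mu_t|\gamma)-\chi\int c_t\mu_t+\frac\chi2\int\big(|\nabla c_t|^2+\lambda c_t^2\big).
\]
Put $\xi=\nabla\log\mu+\nabla V-\chi\nabla c$ and $\bar v=\bar\beta-\chi\nabla c$, so that $j=\mu(\bar v+\nabla V-\xi)$. Combining the last two identities with~\eqref{eq:entropy_identity}, we find, for almost every $t$,
\begin{align*}
\Phi_t-\Phi_0+\chi\theta\int_0^t\|\partial_sc_s\|_2^2\,\d s&=\int_0^t\!\!\int\xi\cdot(\bar v+\nabla V-\xi)\,\mu\\
&\leq\frac14\int_0^t\!\!\int|\bar v+\nabla V|^2\mu\leq2H_\tau(\mu)+2T .
\end{align*}
The last step uses Jensen's inequality and~\eqref{eq:formula}.

We have $\Phi_0\leq C(1+H_\tau(\mu))$ by Lemma~\ref{lem:fisher}. Also $\|c_t\|_2^2\leq2\|c_0\|_2^2+2T\int_0^t\|\partial_sc_s\|_2^2\,\d s$. With $\alpha=\theta/T$, it follows that
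\[
I(\mu_t|\gamma)\leq C\big(1+H_\tau(\mu)\big)+\chi\Big(\int c_t\mu_t-\frac12\int\big(|\nabla c_t|^2+\alpha c_t^2\big)\Big).
\]
Let $G_\alpha$ be the Green function of $\alpha-\Delta$. Completing the square bounds the last bracket by $\frac12\iint G_\alpha(z-y)\mu_t(\d z)\mu_t(\d y)$. Moreover, $G_\alpha(z)\leq\frac1{2\pi}\log_+\frac1{|z|}+C_\alpha$.

Since $\chi<8\pi$, we can choose $a\in(\chi/4\pi,2)$. The entropy inequality gives, uniformly in $z$,
\begin{equation}\label{eq:log}
a\int\log_+\frac1{|z-y|}\,\mu_t(\d y)\leq I(\mu_t|\gamma)+\log\int\big(|z-y|^{-a}\vee1\big)\gamma(y)\,\d y\leq I(\mu_t|\gamma)+C .
\end{equation}
Therefore
\[
\Big(1-\frac{\chi}{4\pi a}\Big)I(\mu_t|\gamma)\leq C\big(1+H_\tau(\mu)\big)
\]
for almost every $t$. Lower semicontinuity of the entropy extends this to all $t\leq\tau$, which proves~\eqref{eq:entropy_bound}.

\section{Fundamental estimates}\label{sec:estimates}

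In this section $C_0$ denotes numerical constants. We will require $\eps$ to be small a finite number of times, in terms of $\kappa$ only.

\subsection{Potentials of measures without concentration}

Let $\fm(\d u,\d y)=\d u\,\nu_u(\d y)$ be a measure on $[0,\infty)\times\R^2$, with $\nu_u(\R^2)\leq1$ and $\nu_u(B(0,\delta))\leq\eps$ for all $u$. Then $\fm(p\leq s)\leq s^2$ for all $s$, and $\fm(p\leq s)\leq\eps s^2$ for $s\leq\delta$. For $q>2$,
\begin{equation}\label{eq:layer}
\int_{\{p>r\}}p^{-q}\,\d\fm\leq q\int_r^\infty s^{-q-1}\,\fm(p\leq s)\,\d s .
\end{equation}

Put $S=\int p^{-7/2}\,\d\fm$. Splitting at $p=r$ gives, for every $r>0$,
\[
\int p^{-3}\,\d\fm\leq r^{1/2}S+\frac{3\eps}r+\frac3\delta,\qquad\int p^{-5/2}\,\d\fm\leq rS+5r^{-1/2}.
\]
Taking $r=(\eps/S)^{2/3}$ in the first bound and $r=S^{-2/3}$ in the second, we obtain
\begin{equation}\label{eq:hedberg}
\int p^{-3}\,\d\fm\leq4\eps^{1/3}S^{2/3}+\frac3\delta,\qquad\int p^{-5/2}\,\d\fm\leq6S^{1/3}.
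\end{equation}

Suppose in addition that $\fm(p\leq s)\leq As^4$ for all $s>r$, where $r\geq0$. Splitting the integral in~\eqref{eq:layer} at $s=\sqrt{\eps/A}$ gives
\begin{equation}\label{eq:hedberg2}
\int_{\{p>r\}}p^{-3}\,\d\fm\leq6\sqrt{\eps A}+\frac3\delta .
\end{equation}

\subsection{Close encounters}

We prove Item~\ref{e:particles}. Let $\Lambda$ denote the bracket on the right-hand side of that estimate, and assume that it is finite. Let $\sigma$ be the minimum of $\tau_\delta$ and the first time at which $\sum_i\int_0^tS^i_s\,\d s$ reaches $n$. Write
\[
\langle Y\rangle=\frac1N\sum_i\E\int_0^\sigma Y^i_t\,\d t .
\]
Thus $\langle S\rangle<\infty$.

For $t<\tau_\delta$, apply~\eqref{eq:hedberg} with $\nu_u=\frac1N\sum_{j\neq i}\delta_{X^i_t-X^j_{t-u}}$ for $u\leq t$, and $\nu_u=0$ for $u>t$. This gives
\begin{equation}\label{eq:drift}
|b^i_t|\leq4\kappa\eps^{1/3}(S^i_t)^{2/3}+C_\delta .
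\end{equation}
Put $a^i=|b^i|+|v^i|$. By Young's inequality, for every $Y\geq0$,
\begin{equation}\label{eq:young}
a^i\,Y^{1/3}\leq5\kappa\eps^{1/3}(S^i+Y)+C_\delta\big(1+|v^i|^2\big).
\end{equation}
For $\eta\in(0,1)$, define $R_\eta^i$ and $S^i_\eta$ like $R^i$ and $S^i$, with $\eta+|z|^2$ in place of $|z|^2$.

\medskip
\noindent\textbf{First step: equal times.} Let $q=\eta+|z|^2$ and $\psi(z)=1-\exp(-q^{1/4})$. Then $0\leq\psi\leq1$, $|\nabla\psi|\leq\frac12q^{-1/4}$, and
\[
\Delta\psi\geq\frac14q^{-3/4}\big(1-q^{1/4}\big)e^{-q^{1/4}}\geq\frac18q^{-3/4}-C_0 .
\]
Apply It\^o's formula to $N^{-2}\sum_{i\neq j}\psi(X^i_t-X^j_t)$ up to time $\sigma$. By Jensen's inequality,
\[
\frac1N\sum_{j\neq i}|\nabla\psi(X^i_t-X^j_t)|\leq\frac12(R^i_\eta)^{1/3}.
\]
Hence
\[
\frac14\langle R_\eta\rangle\leq1+C_0T+\langle aR_\eta^{1/3}\rangle .
\]
We use~\eqref{eq:young}, absorb $\langle R_\eta\rangle$, and let $\eta\to0$. If $\kappa\eps^{1/3}\leq1/40$, this gives
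\begin{equation}\label{eq:R}
\langle R\rangle\leq40\kappa\eps^{1/3}\langle S\rangle+C_\delta\Lambda .
\end{equation}

\medskip
\noindent\textbf{Second step: different times.} Now let $q=\eta+u+|z|^2/9$ and $\phi(u,z)=q^{-3/4}$. We have $\partial_u\phi=-\frac34q^{-7/4}$ and
\[
\Delta\phi=-\frac13q^{-7/4}+\frac{7}{108}|z|^2q^{-11/4}\leq\frac14q^{-7/4}.
\]
Consequently,
\[
(\partial_u+\Delta)\phi\leq-\frac12(\eta+p^2)^{-7/4},\qquad|\nabla\phi|\leq C_0p^{-5/2},\qquad\phi(0,z)\leq C_0|z|^{-3/2}.
\]

Fix $s$ and $i\neq j$. On the event $\{s<\sigma\}$, apply It\^o's formula to $t\mapsto\phi(t-s,X^i_t-X^j_s)$ on $[s,\sigma]$. Take expectations and discard the terminal value, which is nonnegative. Then integrate over $s$, sum over $i\neq j$, and divide by $N^2$. The second bound in~\eqref{eq:hedberg} controls the gradient term, and we obtain
\[
\frac12\langle S_\eta\rangle\leq C_0\langle R\rangle+C_0\langle aS^{1/3}\rangle .
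\]
Let $\eta\to0$, and use~\eqref{eq:young} and~\eqref{eq:R}. The result is
\[
\langle S\rangle\leq C_0\kappa\eps^{1/3}\langle S\rangle+C_\delta\Lambda .
\]
For small $\eps$ this gives $\langle S\rangle\leq C_\delta\Lambda$. The bounds on $R$ and $b$ follow from~\eqref{eq:R} and~\eqref{eq:drift}. Letting $n\to\infty$ completes the proof.

\subsection{Square integrability of the limit}

We prove Item~\ref{e:limit}, and may assume that its right-hand side is finite. In this subsection $C'$ denotes finite constants that may depend on everything except the scale $r$. Set
\[
\mu_t^r(z)=r^{-2}\mu_t(B(z,r)),\qquad\Pi(r)=\|\mu^r\|_{2,2}^2 .
\]
Two discs of radius $r$ whose centres are within distance $r$ overlap in an area of at least $r^2$. They are disjoint if the distance exceeds $2r$. Hence
\begin{equation}\label{eq:overlap}
\begin{split}
(\mu_t\otimes\mu_s)(|z-y|\leq r)&\leq r^2\int\mu^r_t\mu^r_s\,\d z,\\
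\|\mu^r_t\|_2^2&\leq\pi r^{-2}(\mu_t\otimes\mu_t)(|z-y|\leq2r).
\end{split}
\end{equation}
By~\eqref{eq:apriori}, $\Pi(r)\leq C'r^{-1/2}$. Therefore
\[
\Pi^*(r):=\sup_{s\leq r}\,(s/r)^{1/2}\,\Pi(s)<\infty .
\]
We will show that $\Pi^*(r)$ stays bounded as $r\to0$. Fix $r\leq\eps\delta$.

For $t\leq\tau$ and $z\in\R^2$, let $\fm_{t,z}$ be the image of $\d s\,\mu_s(\d y)$, $s\in[0,t]$, under the map $(s,y)\mapsto(t-s,z-y)$. Define
\begin{gather*}
F_1(t,z)=\int_{\{p\leq r\}}p^{-3}\,\d\fm_{t,z},\qquad F_2(t,z)=\int_{\{p>r\}}p^{-3}\,\d\fm_{t,z},\\
G(t,z)=\int\frac{\mu_t(\d y)}{r\vee|z-y|}=\int_r^\infty\frac{\mu_t(B(z,s))}{s^2}\,\d s .
\end{gather*}
Then $|k\star\mu|\leq\kappa(F_1+F_2)$. Also $G\leq\eps/r+1/\delta\leq2\eps/r$.

\medskip
\noindent\textbf{First step: scales below $r$.} Put $r_n=2^{-n}r$. The first bound in~\eqref{eq:overlap} and the Cauchy--Schwarz inequality in space-time give
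\[
\int_0^\tau\!\!\int\fm_{t,z}(p\leq r_n)\,\mu_t(\d z)\,\d t\leq r_n^2\int_0^{r_n^2\wedge\tau}\!\!\int_u^\tau\!\!\int\mu^{r_n}_t\mu^{r_n}_{t-u}\,\d z\,\d t\,\d u\leq r_n^4\,\Pi(r_n).
\]
Summing over the shells $\{r_{n+1}<p\leq r_n\}$, we get
\begin{equation}\label{eq:near}
\int_0^\tau\!\!\int F_1\,\d\mu_t\,\d t\leq8\sum_{n\geq0}r_n\Pi(r_n)\leq C_0\,r\,\Pi^*(r).
\end{equation}

\medskip
\noindent\textbf{Second step: scales above $r$.} Extend functions by zero outside $[0,\tau]$, and let
\[
\mathsf Mf(t,z)=\sup_{s>0}s^{-2}\int_{B(z,s)}|f(t,\cdot)|+\sup_{s>0}s^{-4}\int_{t-s^2}^t\int_{B(z,s)}|f| .
\]
By the Hardy--Littlewood maximal theorem and its parabolic version, $\mathsf M$ is bounded on $L^2(\R\times\R^2)$.

If $s\geq r$ and $|z'-z|\leq r$, then $\pi\mu_t(B(z,s))\leq\int_{B(z',3s)}\mu^r_t$. Thus
\[
\mu_t(B(z,s))\leq C_0s^2\,\mathsf M\mu^r(t,z'),\qquad\fm_{t,z}(p\leq s)\leq C_0s^4\,\mathsf M\mu^r(t,z').
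\]
By~\eqref{eq:hedberg2}, and the same computation for $G$,
\[
F_2(t,z)^2+G(t,z)^2\leq C_0\eps\,\mathsf M\mu^r(t,z')+C_0\delta^{-2}.
\]
Average over $z'\in B(z,r)$ and integrate against $\mu_t(\d z)\,\d t$. We obtain
\begin{equation}\label{eq:far}
\int_0^\tau\!\!\int(F_2^2+G^2)\,\d\mu_t\,\d t\leq C_0\eps\int_0^\tau\!\!\int\mu^r\,\mathsf M\mu^r\,\d z\,\d t+C'\leq C_0\eps\,\Pi(r)+C' .
\end{equation}

\medskip
\noindent\textbf{Third step: closing the estimate.} Let
\[
\psi(z)=\frac12\log\frac{r^2+|z|^2}{1+|z|^2}.
\]
This function satisfies
\[
-1-\log_+\frac1{|z|}\leq\psi\leq0,\qquad|\nabla\psi|\leq\frac1{r\vee|z|},\qquad\Delta\psi\geq\frac{2}{25r^2}\mathbf 1_{|z|\leq2r}-2 .
\]
Apply It\^o's formula to $\psi(X_t-X'_t)$ on $[0,\tau]$, where $X'$ is an independent copy of $X$. The drifts are integrable by~\eqref{eq:near} and~\eqref{eq:far}. The terminal term is nonpositive. The initial term is bounded uniformly in $r$, by~\eqref{eq:log} at $t=0$ with $a=1$ and Lemma~\ref{lem:fisher} with $\tau=0$.

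Integrating out $X'$ in the drift terms, and using the second bound in~\eqref{eq:overlap}, we find
\[
\Pi(r)\leq C'+C_0\,\E\int_0^\tau\Big(|v_t|+\|e\|_\infty+\kappa F_1(t,X_t)+\kappa F_2(t,X_t)\Big)G(t,X_t)\,\d t .
\]
For the term containing $F_1$, use $G\leq2\eps/r$ and~\eqref{eq:near}. For the other terms, use Young's inequality and~\eqref{eq:far}. Since $\kappa\geq1$, this gives
\[
\Pi(r)\leq C'+C_0\kappa\eps\,\Pi^*(r)\qquad\text{for all }r\leq\eps\delta .
\]
For $s\leq r$ we have $(s/r)^{1/2}\Pi^*(s)\leq\Pi^*(r)$. Apply the last bound at scale $s$, multiply by $(s/r)^{1/2}$, and take the supremum. Then
\[
\Pi^*(r)\leq C'+C_0\kappa\eps\,\Pi^*(r).
\]
As $\Pi^*(r)$ is finite, we conclude for small $\eps$ that $\Pi^*(r)\leq2C'$.

Since $\mu^r\to\pi\mu$ weakly as $r\to0$, the measure $\mu_t(\d z)\,\d t$ has a density with $\|\mu\|_{2,2}<\infty$. Now~\eqref{eq:hedberg2} with $r=0$ gives $|k\star\mu|^2\leq C'(1+\mathsf M\mu)$. Hence $\E\int_0^\tau|b_\mu(t,X)|^2\,\d t<\infty$.

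By Lemma~\ref{lem:girsanov}, $\mu\in\sE_\tau$ and $(\beta^\mu-b_\mu)(t,X)=\E[v_t\,|\,X_s,\,s\leq t]$. The claimed bound follows from~\eqref{eq:formula} and Jensen's inequality.

\section{Decoupling}\label{sec:decoupling}

We prove Lemma~\ref{lem:decoupling}. Pass to a subsequence along which $\delta_N\leq\delta$ and $\P(A_N)\geq e^{-N(M+o(1))}$. Then~\eqref{eq:system} holds up to time $\tau_\delta$.

\subsection{The conditioned system}

Let $\tilde\P=\P(\,\cdot\,|A_N)$, so that $I(\tilde\P|\P)\leq N(M+o(1))$. By Item~\ref{g:1} of Lemma~\ref{lem:girsanov}, under $\tilde\P$,
\[
\d X^i=(b^i+v^i)\,\d t+\sqrt2\,\d\tilde W^i\qquad\text{on }[0,\tau_\delta],
\]
where $(\tilde W^i)_i$ is a Brownian motion.

Choose an index $J$ uniformly from $\{1,\dots,N\}$, independently of everything else, and add it to the initial $\sigma$-field. Relative entropy is convex, and it is superadditive with respect to product measures. Therefore
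\begin{equation}\label{eq:cost}
I\big(\mathrm{Law}(X^J_0)\,\big|\,\rho_0\big)+\frac14\tilde\E\int_0^T|v^J_t|^2\,\d t\leq M+o(1).
\end{equation}
Item~\ref{e:particles} of Lemma~\ref{lem:estimates} then gives a constant $C$, independent of $N$, with
\begin{equation}\label{eq:moments}
\tilde\E\int_0^{\tau_\delta}\big(R^J_t+S^J_t+|b^J_t|^{3/2}\big)\,\d t\leq C .
\end{equation}

By~\eqref{eq:cost}, the initial positions $X_0^J$ are tight. By~\eqref{eq:cost} and~\eqref{eq:moments}, the integrated drifts are bounded in probability in the H\"older space of exponent $1/3$. So the triples $(\hat X^J,\tilde W^J,\int_0^\cdot v^J_s\,\d s)$ are tight. The law of $\hat X^J$ is $\tilde\E\hat L_N$, and hence the random measures $\hat L_N$ are tight too~\cite{sznitman}.

\subsection{Localizing around one measure}

Along a further subsequence, $(\hat L_N,\tau_\delta)$ converges in law under $\tilde\P$. Let $(\mu,\tau)$ be a point in the support of the limit. Each neighbourhood of this point has $\tilde\P$-probability bounded away from zero for large $N$. So there are $\eta_N\to0$ such that the events
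\[
A_N'=A_N\cap\big\{\dbl(\hat L_N,\mu)+|\tau_\delta-\tau|<\eta_N\big\}
\]
satisfy $\P(A_N')\geq\P(A_N)/N$ for large $N$.

Choose $\omega_N\in A_N'$. The last assertion of the lemma follows from the continuity of $m^\delta$, because $\tau_\delta<T$ implies $m^\delta_{\tau_\delta}(\hat L_N)\geq\eps$.

We now repeat the previous subsection with $A_N'$ in place of $A_N$. The bounds~\eqref{eq:cost} and~\eqref{eq:moments} still hold, and $(\hat L_N,\tau_\delta)$ converges to the deterministic pair $(\mu,\tau)$. Along a subsequence,
\[
\Big(\hat X^J,\tilde W^J,\int_0^\cdot v^J_s\,\d s\Big)\longrightarrow\Big(X,W,\int_0^\cdot v_s\,\d s\Big)\qquad\text{in law}.
\]
Here $X$ has law $\mu$, and $W$ is a Brownian motion for the filtration generated by the triple. By lower semicontinuity, the third component is indeed absolutely continuous, and
\begin{equation}\label{eq:limit_cost}
I(\mu_0|\rho_0)+\frac14\E\int_0^T|v_t|^2\,\d t\leq M .
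\end{equation}
If $\tau=0$, this proves the lemma.

\subsection{Freezing the empirical measure}

Assume that $\tau>0$. On $\{\tau_\delta>0\}$ we have $m^\delta_{\tau_\delta}(\hat L_N)\leq\eps$, so $m^\delta_\tau(\mu)\leq\eps$.

Truncate the kernels $|z|^{-3/2}$ and $p^{-7/2}$ at height $n$ in~\eqref{eq:moments}, let $N\to\infty$, and then let $n\to\infty$. The missing terms $j=i$ contribute $O(n/N)$. We obtain~\eqref{eq:apriori}, as well as
\begin{equation}\label{eq:limit_S}
\E\int_0^\tau\!\!\int_0^t\!\!\int p(t-s,X_t-y)^{-7/2}\,\mu_s(\d y)\,\d s\,\d t\leq C .
\end{equation}

For $r>0$, split $k_N$ into a near part $\zeta(p/r)k_N$ and a far part $(1-\zeta(p/r))k_N$, and split $k$ in the same way. The far parts are bounded and continuous, and they converge uniformly as $N\to\infty$. So the far drift is, up to a uniformly small error, a bounded continuous function of the path and of $\hat L_N$. It therefore passes to the limit with $\hat L_N$ replaced by $\mu$. The external drift passes to the limit by (A2).

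The near parts are bounded by $\kappa(2r)^{1/2}p^{-7/2}$. By~\eqref{eq:moments} and~\eqref{eq:limit_S}, they contribute $O(r^{1/2})$ in expectation to the integrated drift, both before and after the limit. Letting $r\to0$, we conclude that
\[
X_t=X_0+\int_0^t\big(b_\mu(s,X)+v_s\big)\,\d s+\sqrt2\,W_t\qquad\text{for }t\leq\tau .
\]
Item~\ref{e:limit} of Lemma~\ref{lem:estimates} and~\eqref{eq:limit_cost} now give $H_\tau(\mu)\leq M$. This completes the proof.

\section{The mean-field limit}\label{sec:lln}

\begin{proof}[Proof of Theorem~\ref{t:lln}]
Uniqueness is Item~\ref{r:unique} of Lemma~\ref{lem:rate}. Since $\mu^*\ll P$, its marginals have no atoms. We can therefore fix $\delta$ with $m^\delta_T(\mu^*)<\eps$.

Let $A_N$ be the event in the theorem, and suppose that $\limsup_N\frac1N\log\P(A_N)=0$. Lemma~\ref{lem:decoupling} with $M=0$ provides a pair $(\mu,\tau)$ with $H_\tau(\mu)=0$. Thus $\mu$ is a McKean--Vlasov law on $[0,\tau]$, and it agrees with $\mu^*$ on $\sF_\tau$.

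In particular, $m^\delta_\tau(\mu)<\eps$. By the last part of Lemma~\ref{lem:decoupling}, $\tau=T$ and $L_N(\omega_N)\to\mu=\mu^*$. Moreover $\tau_{\delta_N}(\omega_N)\geq\tau_\delta(\omega_N)=T$ for large $N$. This contradicts $\omega_N\in A_N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KS}]
Let $\rho$ be a bounded solution. Since $\|\nabla K_u\|_1\leq Cu^{-1/2}$, the field $\nabla c$ is bounded. Let $\mu^*\in\sE_T$ be the law of the diffusion with drift $\chi\nabla c$ and initial law $\rho_0$.

By It\^o's formula, the marginals $\mu_t^*$ solve the first equation of~\eqref{eq:mild}, regarded as a linear equation with $c$ given. Hence
\[
\|\mu^*_t-\rho_t\|_1\leq C\int_0^t(t-s)^{-1/2}\|\mu^*_s-\rho_s\|_1\,\d s,
\]
and so $\mu_t^*=\rho_t$. It follows that $b_{\mu^*}=\chi\nabla c$ and $\mu^*=Q_{\mu^*}$.

If $\chi<8\pi$, apply Theorem~\ref{t:ldp}, whose proof below does not use this corollary. The upper bound for the whole space gives $\inf H=0$. The infimum is attained because $H$ is good, and a minimizer is a McKean--Vlasov law.
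\end{proof}

\section{Large deviations}\label{sec:ldp}

\subsection{Lower bound for open sets}\label{sec:lower}

We show, under (A1)--(A3) alone, that
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\frac1N\log\P(L_N\in O)\geq-H(\mu)\qquad\text{for $O$ open and $\mu\in O$}.
\end{equation}
We may assume that $\mu\in\sE_T$. By Item~\ref{r:dense} of Lemma~\ref{lem:rate}, we may also assume that $\d\mu/\d P$ is bounded and that $v=\beta^\mu-b_\mu$ satisfies (A2).

Define $\tilde\P$ by
\[
\frac{\d\tilde\P}{\d\P}=\prod_{i=1}^N\frac{\d\mu_0}{\d\rho_0}(X^i_0)\,\exp\Big\{\frac1{\sqrt2}\int_0^Tv(t,X^i)\cdot\d W^i_t-\frac14\int_0^T|v(t,X^i)|^2\,\d t\Big\}.
\]
Under $\tilde\P$, the processes $X^i$ form a solution in the sense of Definition~\ref{def:solution}, with initial law $\mu_0$ and external drift $e+v$. These data satisfy (A1) and (A2), and $\eps$ is unchanged.

The drift of $\mu$ is $e+v+k\star\mu$, which is bounded. So $\mu$ is a McKean--Vlasov law for the new data. Theorem~\ref{t:lln} gives $L_N\to\mu$ in $\tilde\P$-probability.

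The map $x\mapsto\int_0^T|v(t,x)|^2\,\d t$ is bounded and continuous. By~\eqref{eq:formula},
\[
\frac1NI(\tilde\P|\P)=I(\mu_0|\rho_0)+\frac14\tilde\E\int\!\!\int_0^T|v(t,x)|^2\,\d t\,L_N(\d x)\longrightarrow H(\mu).
\]
Since $\tilde\P(L_N\in O)\to1$, the bound~\eqref{eq:lower} follows from~\eqref{eq:event}.

\subsection{The local principle}

Let the marginals of $\mu$ have no atoms, and fix $\delta$ with $m_T^\delta(\mu)<\eps$. Suppose that the limit in Item~\ref{ldp:local} of Theorem~\ref{t:ldp} is at least $-M$, with $M<\infty$. A diagonal argument gives $\eta_N\to0$ such that the events $A_N=\{\dbl(L_N,\mu)<\eta_N\}$ satisfy the hypothesis of Lemma~\ref{lem:decoupling}.

For large $N$, we have $\tau_\delta=T$ on $A_N$. The pair provided by the lemma must therefore be $(\mu,T)$, and so $H(\mu)\leq M$. Together with~\eqref{eq:lower}, this proves Item~\ref{ldp:local}.

\subsection{Upper bound and compactness in the subcritical case}

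Consider the Keller--Segel case with $\chi<8\pi$, and fix $M<\infty$. By Item~\ref{r:subcritical} of Lemma~\ref{lem:rate}, there is $\delta$ such that $H_\tau(\mu)\leq M$ implies $m^\delta_\tau(\mu)<\eps$. With this $\delta$, Lemma~\ref{lem:decoupling} takes the following form.
\begin{quote}
If $\limsup_N\frac1N\log\P(A_N)\geq-M$, then along a subsequence there are $\omega_N\in A_N$ with $\tau_{\delta_N}(\omega_N)=T$ and $L_N(\omega_N)\to\mu$, where $H(\mu)\leq M$.
\end{quote}
We apply this statement three times.

First take $A_N=\{\tau_{\delta_N}<T\}$. The conclusion is then impossible, so $\limsup_N\frac1N\log\P(A_N)<-M$. Since $M$ is arbitrary, the last assertion of Theorem~\ref{t:ldp} follows.

Next take $A_N=\{L_N\in F\}$ with $F$ closed. If the hypothesis holds, then $F$ contains a point $\mu$ with $H(\mu)\leq M$. This is the upper bound.

Finally, let $(\mu^n)$ be a sequence with $H(\mu^n)\leq M$. By~\eqref{eq:lower}, there are increasing integers $N_n$ such that the events $A_{N_n}=\{\dbl(L_{N_n},\mu^n)<1/n\}$ have probability at least $e^{-N_n(M+1/n)}$. Take $A_N$ empty for all other $N$. We obtain a subsequence of $(\mu^n)$ that converges to some $\mu$ with $H(\mu)\leq M$. Hence $\{H\leq M\}$ is compact, and the proof of Theorem~\ref{t:ldp} is complete.

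\appendix

\section{Construction of the particle system}\label{app:existence}

Fix $N$ and $\delta=\delta_N$, and replace $k_N$ by the bounded kernel $(1-\zeta(np))k_N$. The drifts are then bounded. Girsanov's theorem provides a solution $(X^{n},W^n)$ on $[0,T]$, with the law of $X^n$ equivalent to $P^{\otimes N}$.

Under $P^{\otimes N}$, the density of $X^i_t$ is bounded by $\|\rho_0\|_\infty$. So for $i\neq j$ the expectation of $p(t-s,X_t^i-X_s^j)^{-7/2}$ is at most $C(t-s)^{-3/4}$. Hence $\int_0^TS^i_t\,\d t<\infty$ almost surely, for every $n$.

Let $\tau^n$ be the time $\tau_\delta$ of this system. Item~\ref{e:particles} of Lemma~\ref{lem:estimates}, with $v=0$, bounds the expectation of $\int_0^{\tau^n}(S^i_t+|b^i_t|^{3/2})\,\d t$ uniformly in $n$. Therefore $(X^n_{\cdot\wedge\tau^n},W^n,\tau^n)$ is tight. Let $(X,W,\tau')$ be a limit point in law. Then $W$ is a Brownian motion for the filtration generated by $(X,W)$.

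Fatou's lemma gives $\int_0^{\tau'}S^i_t\,\d t<\infty$ almost surely. Splitting the kernel into near and far parts, as in Section~\ref{sec:decoupling}, shows that the equation in~\eqref{eq:system} holds for $t\leq\tau'$. By continuity of $m^\delta$, either $\tau'=T$ or $m^\delta_{\tau'}(L_N)\geq\eps$. In both cases $\tau_\delta\leq\tau'$. This proves Proposition~\ref{prop:existence}.

\section{The entropy identity}\label{app:entropy}

We prove Lemma~\ref{lem:fisher}. By (A1), $e^{V/3}$ is integrable with respect to $\rho_0$. The entropy inequality gives $\int V\,\d\mu_0\leq C(1+I(\mu_0|\rho_0))$. Since $\rho_0$ is bounded, the first bound of the lemma follows. As $V$ is Lipschitz, we also have $\sup_{t\leq\tau}\int V\,\d\mu_t<\infty$.

It\^o's formula gives $\partial_t\mu=\Delta\mu-\nabla\cdot(\mu\bar\beta)$. Let a superscript $\eta$ denote convolution with $\eta^{-2}\gamma(\cdot/\eta)$. The density $\mu^\eta$ is smooth, and
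\[
|\nabla\mu^\eta|\leq C_\eta\mu^\eta,\qquad|\log\mu^\eta|\leq C_\eta V .
\]
We may therefore integrate by parts: a cutoff at radius $l$ produces an error $O(l^{-1}\log l)$. This proves~\eqref{eq:entropy_identity} for $\mu^\eta$, with current $(\mu\bar\beta)^\eta-\nabla\mu^\eta$.

By Jensen's inequality,
\[
\int\mu_t^\eta\log\mu_t^\eta\leq\int\mu_t\log\mu_t,\qquad\int\frac{|(\mu\bar\beta)^\eta|^2}{\mu^\eta}\leq\int|\bar\beta|^2\mu .
\]
Also $\int V\,\d\mu^\eta_t\to\int V\,\d\mu_t$. With lower semicontinuity, we get $I(\mu^\eta_t|\gamma)\to I(\mu_t|\gamma)$.

Since $I(\mu^\eta_\tau|\gamma)\geq0$, the identity for $\mu^\eta$ and Young's inequality give
\[
\frac12\int_0^\tau\sJ(\mu^\eta_t)\,\d t\leq I(\mu_0^\eta|\gamma)+C\Big(1+E_\mu\int_0^\tau|\beta^\mu|^2\,\d t\Big).
\]
Letting $\eta\to0$ yields the bound on the Fisher information.

Finally, let $f=\nabla\mu$ or $f=\mu\bar\beta$. The functions $f^\eta/\sqrt{\mu^\eta}$ converge to $f/\sqrt\mu$ almost everywhere on $\{\mu>0\}$, and their $L^2$ norms do not exceed that of the limit. They therefore converge in $L^2$, and~\eqref{eq:entropy_identity} passes to the limit.

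\begin{thebibliography}{99}

\bibitem{bpr}
R.~Baldasso, A.~Pereira, and G.~Reis.
\newblock Large deviations for interacting diffusions with path-dependent McKean--Vlasov limit.
\newblock {\em Ann. Appl. Probab.}, 32, 2022.

\bibitem{bgk}
P.~Biler, I.~Guerra, and G.~Karch.
\newblock Large global-in-time solutions of the parabolic-parabolic Keller--Segel system on the plane.
\newblock {\em Commun. Pure Appl. Anal.}, 14, 2015.

\bibitem{bjw}
D.~Bresch, P.-E. Jabin, and Z.~Wang.
\newblock Mean field limit and quantitative estimates with singular attractive kernels.
\newblock {\em Duke Math. J.}, 172, 2023.

\bibitem{bdf}
A.~Budhiraja, P.~Dupuis, and M.~Fischer.
\newblock Large deviation properties of weakly interacting processes via weak convergence methods.
\newblock {\em Ann. Probab.}, 40, 2012.

\bibitem{bf}
A.~Budhiraja and W.-T.~L. Fan.
\newblock Uniform in time interacting particle approximations for nonlinear equations of Patlak--Keller--Segel type.
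\newblock {\em Electron. J. Probab.}, 22, 2017.

\bibitem{ct}
T.~Cabana and J.~D. Touboul.
\newblock Large deviations for randomly connected neural networks: I. Spatially extended systems.
\newblock {\em Adv. in Appl. Probab.}, 50, 2018.

\bibitem{cc}
V.~Calvez and L.~Corrias.
\newblock The parabolic-parabolic Keller--Segel model in $\R^2$.
\newblock {\em Commun. Math. Sci.}, 6, 2008.

\bibitem{follmer}
H.~F\"ollmer.
\newblock Time reversal on Wiener space.
\newblock In {\em Stochastic Processes---Mathematics and Physics}, Lecture Notes in Math. 1158. Springer, 1986.

\bibitem{fhm}
N.~Fournier, M.~Hauray, and S.~Mischler.
\newblock Propagation of chaos for the 2D viscous vortex model.
\newblock {\em J. Eur. Math. Soc.}, 16, 2014.

\bibitem{fj}
N.~Fournier and B.~Jourdain.
\newblock Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes.
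\newblock {\em Ann. Appl. Probab.}, 27, 2017.

\bibitem{ft}
N.~Fournier and M.~Toma\v{s}evi\'c.
\newblock Particle approximation of the doubly parabolic Keller--Segel equation in the plane.
\newblock {\em J. Funct. Anal.}, 285, 2023.

\bibitem{hedberg}
L.~I. Hedberg.
\newblock On certain convolution inequalities.
\newblock {\em Proc. Amer. Math. Soc.}, 36, 1972.

\bibitem{hhmt}
J.~Hoeksema, T.~Holding, M.~Maurelli, and O.~Tse.
\newblock Large deviations for singularly interacting diffusions.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 60, 2024.

\bibitem{jtt}
J.-F. Jabir, D.~Talay, and M.~Toma\v{s}evi\'c.
\newblock Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing.
\newblock {\em Electron. Commun. Probab.}, 23, 2018.

\bibitem{ji}
X.~Ji.
\newblock Large deviations for the two-dimensional Dean--Kawasaki equation with Coulomb interactions.
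\newblock arXiv:2609.23730, 2026.

\bibitem{jsw}
X.~Ji, Y.~Sun, and Z.~Wu.
\newblock Dean--Kawasaki equation with Biot--Savart and Keller--Segel interactions: existence and large deviations.
\newblock arXiv:2605.13479, 2026.

\bibitem{ks}
E.~F. Keller and L.~A. Segel.
\newblock Initiation of slime mold aggregation viewed as an instability.
\newblock {\em J. Theoret. Biol.}, 26, 1970.

\bibitem{leonard}
C.~L\'eonard.
\newblock Girsanov theory under a finite entropy condition.
\newblock In {\em S\'eminaire de Probabilit\'es XLIV}, Lecture Notes in Math. 2046. Springer, 2012.

\bibitem{mizoguchi}
N.~Mizoguchi.
\newblock Global existence for the Cauchy problem of the parabolic-parabolic Keller--Segel system on the plane.
\newblock {\em Calc. Var. Partial Differential Equations}, 48, 2013.

\bibitem{stevens}
A.~Stevens.
\newblock The derivation of chemotaxis equations as limit dynamics of moderately interacting stochastic many-particle systems.
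\newblock {\em SIAM J. Appl. Math.}, 61, 2000.

\bibitem{sznitman}
A.-S. Sznitman.
\newblock Topics in propagation of chaos.
\newblock In {\em \'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, Lecture Notes in Math. 1464. Springer, 1991.

\bibitem{tt}
D.~Talay and M.~Toma\v{s}evi\'c.
\newblock A new McKean--Vlasov stochastic interpretation of the parabolic-parabolic Keller--Segel model: the one-dimensional case.
\newblock {\em Bernoulli}, 26, 2020.

\bibitem{tardy}
Y.~Tardy.
\newblock Weak convergence of the empirical measure for the Keller--Segel model in both subcritical and critical cases.
\newblock {\em Electron. Commun. Probab.}, 29, 2024.

\bibitem{tomasevic}
M.~Toma\v{s}evi\'c.
\newblock A new McKean--Vlasov stochastic interpretation of the parabolic-parabolic Keller--Segel model: the two-dimensional case.
\newblock {\em Ann. Appl. Probab.}, 31, 2021.

\end{thebibliography}

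\end{document}
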